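\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}
\newenvironment{mat}{\left(\begin{smallmatrix}}{\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Sh}{Sh}
\newcommand{\bQ}{\mathbf{Q}}\newcommand{\bZ}{\mathbf{Z}}\newcommand{\bF}{\mathbf{F}}
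\newcommand{\bA}{\mathbf{A}}\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cA}{\mathcal{A}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\fo}{\mathfrak{o}}\newcommand{\fn}{\mathfrak{n}}\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fI}{\mathfrak{I}}\newcommand{\sm}{\mathsf{m}}
\newcommand{\ra}{\mathrm{a}}\newcommand{\rd}{\mathrm{d}}\newcommand{\sq}{\mathrm{sq}}
\newcommand{\wt}{\widetilde}\newcommand{\rhobar}{\bar\rho}

\begin{document}

\title{A $p$-adic Shimura correspondence for the metaplectic cover of $\GL_2(\bQ_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq 13$. Under a genericity condition on the reduction, we construct a $p$-adic local Shimura correspondence from genuine unitary Banach space representations of the metaplectic cover of $\GL_2(\bQ_p)$ to those of $\GL_2(\bQ_p)$. It comes from isomorphisms between deformation rings of genuine mod-$p$ representations and of two-dimensional Galois representations, and it interpolates the classical correspondence with the Hodge--Tate weights doubled. We classify the generic irreducible genuine Banach space representations, describe the generic supersingular blocks by the conifold algebra, and show that the correspondence does not descend to semi-simple mod-$p$ representations.
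\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\wt G$ be the metaplectic double cover of $G=\GL_2(\bQ_p)$. A representation of $\wt G$ is \emph{genuine} if the kernel $\mu_2$ of the covering acts non-trivially. Shimura's lifting of modular forms of half-integral weight has a local counterpart, which sends irreducible genuine smooth complex representations of $\wt G$ to representations of $G$, see \cite{Fli}. Witthaus \cite{W1} asked for a $p$-adic version. It should attach an admissible unitary Banach space representation of $G$ to an irreducible genuine one of $\wt G$.

For $G$ itself such representations are classified by the $p$-adic local Langlands correspondence $\rho\mapsto\Pi(\rho)$ \cite{Col,Pas13,CDP}. For $\wt G$, the paper \cite{W1} classifies the irreducible genuine mod-$p$ representations, and finds invariant lattices in locally algebraic unramified principal series of weight at most $p-1$. Its sequel \cite{W2} extends Colmez's functor, but the supersingular representations then give four-dimensional Galois representations, and not the two-dimensional ones that a Shimura lift requires. On the global side, Hill and Loeffler \cite{HL} set up completed cohomology for covering groups, and Ramsey \cite{Ram} interpolated Shimura's lifting over the eigencurve. We know of no earlier construction of the local $p$-adic correspondence. The difficulty is that it has to double Hodge--Tate weights, and no functor is known to do this. We construct it by global means.

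\subsection{Results}
Let $p\geq13$. Call an integer $r$ \emph{generic} if $r\not\equiv 0,\pm1,\pm2 \bmod \frac{p-1}2$. An irreducible genuine mod-$p$ representation is \emph{generic} if $\diag([\lambda],[\lambda]^{-1})$ has an eigenvector with character $\lambda^r$, $r$ generic, in its pro-$p$ Iwahori invariants. A Banach space representation is \emph{generic} if its reduction has such a subquotient.

A two-dimensional mod-$p$ representation $\rhobar$ of the Galois group of $\bQ_p$ is \emph{generic} if it has scalar endomorphisms and its restriction to inertia is an even power of $\omega$ times one of
\[
\text{(I)}\ \ \omega_2^{2r+2}\oplus\omega_2^{p(2r+2)},\qquad
\text{(II)}\ \ \begin{pmatrix}\omega^{2r+2}&*\\0&1\end{pmatrix},\qquad
\text{(III)}\ \ \begin{pmatrix}\omega&*\\0&\omega^{2r+1}\end{pmatrix},
\]
where $3\leq r\leq\frac{p-7}2$. A $p$-adic $\rho$ is \emph{generic} if its reduction has the same semi-simplification as a generic $\rhobar$. Such a $\rho$ satisfies $\det\rho(-1)=1$, and the condition excludes only a proportion $O(1/p)$ of the residual inertial types with this parity.

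Let $\wt\Pi_{n,a_p}=\cInd(\Sym^n)/(\wt T-a_p)$ be the locally algebraic representation of \cite[\S6]{W1}. Let $\Pi_{k,a_p}=\cInd(\Sym^{k-2})/(T-a_p)$ be Breuil's representation of $G$ \cite{Bre}, and $V_{k,a_p}$ the corresponding crystalline representation, with Hodge--Tate weights $0,k-1$. The word ``exceptional'' is explained after Theorem \ref{thmB}.

\begin{thm}\label{thmA}
There is a canonical bijection $\rho\mapsto\wt\Pi(\rho)$,
\[
\left\{\begin{array}{c}\text{Generic semi-simple $\rho$ that are}\\ \text{neither exceptional nor a sum}\\ \text{of two even characters}\end{array}\right\}\cong
\left\{\begin{array}{c}\text{Generic absolutely irreducible}\\ \text{admissible unitary genuine}\\ \text{Banach space representations}\\ \text{with reducible reduction}\end{array}\right\},
\]
with the following properties.
\begin{enumerate}
\item[(i)] $\wt\Pi(\rho\otimes\eta^2)\cong\wt\Pi(\rho)\otimes\eta\circ\det$ for every unitary character $\eta$.
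\item[(ii)] For $n\geq0$ and $|a_p|<1$, there is a non-zero map $\wt\Pi_{n,a_p}\to\wt\Pi(\rho)$ if and only if $\rho\cong V_{2n+3,a_p}$.
\item[(iii)] The reduction of $\wt\Pi(\rho)$ has length two. Up to semi-simplification it depends only on the semi-simplified reduction of $\rho$.
\end{enumerate}
The other generic absolutely irreducible representations are the continuous principal series and, for each central character, exactly one lift of each generic supersingular representation.
\end{thm}

The $p$-adic Shimura lift is $\Sh(\wt\Pi(\rho))=\Pi(\rho)$. On continuous principal series it is given by squaring the inducing characters (Proposition \ref{psblock}). The following theorem pins the bijection down. Determinants and central characters are fixed in it.

\begin{thm}\label{thmB}
To every generic $\rhobar$ there is attached a genuine representation $\tau(\rhobar)$ of length two. There is a unique isomorphism between the universal deformation rings of $\tau(\rhobar)$ and of $\rhobar$ such that the resulting family $\rho\mapsto\wt\Pi(\rho)$ satisfies
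\[
\Hom_{\wt G}(\wt\Pi_{n,a_p}\otimes\eta\circ\det,\wt\Pi(\rho))\neq0\iff
\Hom_G(\Pi_{2n+3,a_p}\otimes\eta^2\circ\det,\Pi(\rho))\neq0
\]
for all $n$, $a_p$ and unitary $\eta$.
\end{thm}

In particular, for every $n$, an irreducible $\wt\Pi_{n,a_p}$ has an invariant lattice whenever $V_{2n+3,a_p}$ is generic. We call a lift $\rho$ of some $\rhobar$ of type (I) or (III) \emph{exceptional} if $\wt\Pi(\rho)$ is reducible. Generic supersingular representations come in pairs $\pi_s,\pi_l$, and these pairs control the exceptional locus.

\begin{thm}\label{thmC}
Let $\pi_s,\pi_l$ be a generic supersingular pair.
\begin{enumerate}
\item[(i)] The endomorphism ring of the projective envelope of $\pi_s^\vee\oplus\pi_l^\vee$ is the completed conifold algebra.
\item[(ii)] The map $\rhobar\mapsto\tau(\rhobar)$ identifies the projective line $\mathbf P\Ext^1(\pi_s,\pi_l)$ with a family of pairwise distinct semi-simplifications $\rhobar^{\,\mathrm{ss}}$. Two of them are of type {\rm(I)} and the others are of type {\rm(III)}.
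\item[(iii)] In the three-dimensional deformation space of each of these $\rhobar$, the exceptional $\rho$ form a smooth curve. Along it, $\wt\Pi(\rho)$ is an extension of the lift of $\pi_s$ by the lift of $\pi_l$.
\end{enumerate}
\end{thm}

The introduction of \cite{W1} anticipates that a $p$-adic correspondence induces a semi-simple mod-$p$ one. By (ii) it does not: the semi-simplified reduction of $\wt\Pi(\rho)$ is constant along a whole projective line of residual Galois representations.

The proofs have three steps. First, we compare trace formulas for a totally definite quaternion algebra and its double cover (Theorem \ref{global}). This replaces Flicker's theorem, which concerns split $\GL_2$; the comparison uses his method, the transfer of conjugacy classes of \cite{KP86}, and elementary functions as in \cite{Lab}. Second, we patch. The axiomatic use of patched modules and the uniqueness argument of Lemma \ref{natural} follow \cite{CEG18}, and the density arguments follow \cite{CDP}. Third, we show that the patched module is flat over the Galois deformation ring and is a universal deformation. For this we work with the graded Iwasawa algebra, as in \cite{BHHMS}. The new point is that three small types, read modulo $p^2$, transport the necessary information from $G$ to $\wt G$. We prove nothing for $p<13$ or for non-generic representations.

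\subsection{Conventions and notations}
Let $k$ be a finite field of characteristic $p$, enlarged when necessary, and let $\cO=W(k)$. It will matter that $p$ is a uniformizer. Banach space representations have coefficients in finite extensions of $\cO[1/p]$ and are identified with their base changes. Write $\varepsilon(z)=z|z|=\omega(z)\langle z\rangle$ with $\langle z\rangle\in1+p\bZ_p$, and identify $\varepsilon$ with the cyclotomic character. Induction and Jacquet modules are unnormalized.

We take the cocycle defining $\wt G$, and its splitting over $K=\GL_2(\bZ_p)$, from \cite[\S2]{W1}. As there, $B,T,Z,I,I_1$ are the standard subgroups, $H\cong I/I_1$ is the finite torus, and $Z^{\sq},T^{\sq}$ are the subgroups of squares. Diagonal matrices and $\nu=\begin{mat}0&1\\p&0\end{mat}$ are lifted with second coordinate $1$. Put $s=\begin{mat}0&1\\1&0\end{mat}$ and $n_\lambda=\begin{mat}1&[\lambda]\\0&1\end{mat}$. The diagonal entries give characters $\ra,\rd$ of $H$, and $\alpha=\ra/\rd$. For $\varphi=\ra^i\rd^j$, let $m(\varphi)\in[0,p-2]$ be the residue of $i-j$ modulo $p-1$. The representation $\Sym^n$ has basis $x^iy^j$, with $x$ fixed by the $n_\lambda$.

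Fix a character $\zeta\colon Z^{\sq}\to\cO^\times$ with Teichm\"uller values. Representations of $\wt G$ are genuine with central character $\zeta$. Those of $G$ have central character $\zeta(z^2)\varepsilon(z)$, and Galois representations have determinant $\zeta(z^2)\varepsilon(z)^2$. Extensions, deformations and projective objects are taken with these characters fixed. This loses nothing: absolutely irreducible admissible unitary representations have a central character \cite{DS}, which a unique twist by a residually trivial character brings into this form.

Compact modules $M$ are right modules. We put $\widehat M=\Hom^{\mathrm{cts}}_{\cO}(M,\cO)$ and $J(M)=(M/p)^\vee$. Projective envelopes are taken in the category dual to that of locally finite smooth representations on $\cO$-torsion modules.

\section{Genuine mod-$p$ representations}

\subsection{Hecke modules}
The operators $\nu$, $T_s=\sum_{\lambda\in\bF_p}n_\lambda s$ and $U=T_s\nu$ act on the $I_1$-invariants of any representation of $G$ or $\wt G$. Let $\cL_\varphi$ be the $\varphi$-eigenspace of $H$ in these invariants. Then $T_s$ maps $\cL_\varphi$ to $\cL_{\varphi^s}$. If $\varphi\neq\varphi^s$, then $T_s^2=p$ on $\cL_\varphi$. In characteristic $p$ the kernel of $T_s$ on $\cL_\varphi$ is then the multiplicity space of the weight $\sigma(\varphi)$ with $I_1$-invariants $\varphi$.

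For $\wt G$, the element $\nu$ maps $\cL_\varphi$ to $\cL_{\nu\varphi}$, where $\nu\varphi=\varphi^s\ra^{(p-1)/2}$, and $\nu^2$ commutes with $T_s$ up to sign. The operators $S_0=T_s$ and $S_1=\nu T_s\nu$ both map $\cL_\varphi$ to $\cL_{\varphi^s}$, and $U^2=S_0S_1$. The \emph{orbit} of $\varphi$ consists of the characters with square $\varphi^2$ or $(\varphi^s)^2$. Let $\cH$ be the genuine pro-$p$ Iwahori Hecke algebra over $k$. We use the following results of \cite{W1}, which descend from $\overline{\bF}_p$ to $k$.
\begin{enumerate}
\item[(W1)] The functor $(-)^{I_1}$ and its left adjoint $\cT$ are inverse bijections between irreducible representations and simple $\cH$-modules. Irreducible representations are infinite dimensional, and admissible ones are locally finite.
\item[(W2)] For a weight $\sigma$, the operator $\wt T$ is injective on $\cInd\sigma$. The cokernel of $\wt T-\lambda$ is a principal series if $\lambda\neq0$, and has two distinct supersingular constituents if $\lambda=0$. Their $I_1$-characters lie in the orbit of $\sigma^{I_1}$. If $\dim\sigma>1$, then $\wt T$ acts on multiplicity spaces of $\sigma$ as $U^2$.
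\item[(W3)] Principal series $\Ind\kappa$ are indexed by characters $\kappa$ of $T^{\sq}$. Their self-extensions are induced from the torus. The only other non-split extensions between them are of $\Ind(\kappa^s(\omega\otimes\omega^{-1}))$ by $\Ind\kappa$, and they are unique.
\end{enumerate}

Let $\fo$ be a generic orbit, that is, one on which $m$ takes generic values. It has eight elements, and
\begin{equation}\label{isolated}
\varphi\alpha^j\notin\fo\qquad\text{for }\varphi\in\fo,\ 0<|j|\leq2.
\end{equation}
It consists of two $\nu$-orbits. On one of them $3\leq m\leq\frac{p-7}2$; we call its characters \emph{small}, and the others \emph{large}. Fix a small $\psi$. By \cite[\S3.3]{W1}, an $\cH$-module supported on $\fo$ is a pair $(\cL_\psi,\cL_{\psi^s})$ with maps $S_0,S_1$ in both directions such that $S_0^2=S_1^2=0$. There are two supersingular modules $\sm_s,\sm_l$, supported on the small and on the large characters. Put $\pi_s=\cT(\sm_s)$ and $\pi_l=\cT(\sm_l)$. The two modules have no self-extensions, and $\Ext^1$ between them is two-dimensional in either direction.

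We say that a module lies in the \emph{chart of $\psi$} if $S_1\colon\cL_\psi\to\cL_{\psi^s}$ is bijective. These modules are closed under extensions. The functor $\cL_\psi$ identifies them with modules over
\[
k[u,u']/(uu'),\qquad u=S_0S_1,\quad u'=S_1^{-1}S_0 .
\]
Let $\sm(u_0,u_0')$ be the module attached to a $k$-point. It is principal if $u_0\neq0$. If $u_0=0$, it is the non-split extension of $\sm_s$ by $\sm_l$ with class $[S_0:S_1]=[u_0':1]$. Passing from $\psi$ to $\nu\psi$ interchanges $S_0$ and $S_1$ up to scalars. So the two charts together contain all principal modules supported on $\fo$, and all non-split extensions of $\sm_s$ by $\sm_l$.

\subsection{Graded modules}
Let $\Lambda=\cO\llbracket I_1\cap\SL_2(\bQ_p)\rrbracket$, with augmentation ideal $\mathfrak a$ and maximal ideal $\fm_\Lambda$. Let $\fn$ be the maximal ideal of $\Lambda/p$. The ideal $\mathfrak a$ is generated by
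\[
X=\tfrac1{p-1}\sum_{\lambda\in\bF_p^\times}[\lambda]^{-1}n_\lambda\quad\text{and}\quad Y=\nu X\nu^{-1},
\]
which have $H$-weights $\alpha$ and $\alpha^{-1}$. The ring $\gr_\fn(\Lambda/p)$ is the enveloping algebra of the Heisenberg Lie algebra generated by $X,Y$ \cite[\S5.3]{BHHMS}. It is free over the polynomial ring $k[XY,YX]$. So $XY,YX$ is a regular sequence in it, and the quotient is $k[X,Y]/(XY)$. For admissible $\pi$ of linear growth, the multiplicity $e(\pi)=\lim_j\dim\pi[\fn^j]/j$ is additive in exact sequences, and it vanishes only if $\pi$ is finite dimensional.

A \emph{string} is a representation of $I$ that restricts to $C^\infty(\bZ_p,k)$ on the upper or on the lower unipotent subgroup. It is uniserial with $e=1$, and its successive characters are $\varphi\alpha^{-j}$, respectively $\varphi\alpha^{j}$, for $j\geq0$.

\begin{lem}\label{mult}
Every absolutely irreducible genuine $\pi$ has $e(\pi)=8$. The spaces $\Ext^1(\pi_s,\pi_l)$ and $\Ext^1(\pi_l,\pi_s)$ embed into the corresponding two-dimensional spaces for $\cH$.
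\end{lem}

\begin{proof}
A principal series is a sum of eight strings. By \cite[\S4.4.3]{W1}, a supersingular $\pi$ is the quotient of a sum of eight strings by a diagonal copy of the four-dimensional space $\pi^{I_1}$. This gives $e(\pi)=8$.

It also shows, for $\pi\in\{\pi_s,\pi_l\}$, that $\pi[\fn^3]/\pi^{I_1}$ only involves characters $\varphi\alpha^j$ with $\varphi\in\fo$ and $0<|j|\leq2$. By \eqref{isolated}, $XY$ and $YX$ kill the generators of $\gr\pi^\vee$. The surjection $(\pi^{I_1})^\vee\otimes k[X,Y]/(XY)\to\gr\pi^\vee$ is then bijective, as both sides have multiplicity $8$. The Koszul resolution shows that $H^1(I_1\cap\SL_2,\pi)$ only involves characters of $\pi^{I_1}$. Hence extensions between $\pi_s$ and $\pi_l$ stay exact on $I_1$-invariants. By (W1) they split if their invariants do.
\end{proof}

\section{Types modulo $p^2$}

\subsection{Types and their doubles}
Put
\[
W_n=\Sym^n\otimes\langle\det\rangle^{-n/2},\qquad W_n'=\Sym^{2n+1}\otimes\langle\det\rangle^{-n}.
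\]
A \emph{type} is a representation $V=W_n\otimes\theta$ whose central character is compatible with $\zeta$. It is either an \emph{$I$-type}, with $\theta$ a character of $H$, or a \emph{$K$-type}, with $\theta=\omega^j\circ\det$. Its \emph{double} is $V'=W_n'\otimes\theta^2$. We call $V$ \emph{regular} if it is a $K$-type or if $\theta^2\neq(\theta^s)^2$. We always use the lattice spanned by the monomials, and put $M(V)=M\otimes V$, the tensor product being over $\cO\llbracket I\rrbracket$ or $\cO\llbracket K\rrbracket$. Its dual is $\Hom(V,\widehat M)$.

The \emph{Hecke operator} of a regular $I$-type is $U^2$ acting on the image of $x^n$. That of its double is $U$ acting on the image of $x^{2n+1}$. For a $K$-type and its double the Hecke operators are $\wt T$ and $T$. On an unramified principal series their eigenvalues are the sums of the two eigenvalues of $U^2$ and of $U$, respectively.

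Matrix coefficients of $K$-types are dense among continuous functions on $K$ with the given central character. Therefore:
\begin{equation}\label{capture}
\parbox{0.85\textwidth}{a continuous map between projective $\cO\llbracket K\rrbracket$-modules is zero if it is zero on $M(V)$ for all $K$-types $V$.}
\end{equation}

\subsection{Two computations}
Let $M$ be a projective compact $\cO\llbracket I\rrbracket$-module, and let $e_\varphi\in\cO[H]$ be the idempotent of $\varphi$. Put $\mathfrak b=p^2\Lambda+p\mathfrak a+\mathfrak a^3$ and
\[
N_\varphi(M)=(M/M\fm_\Lambda)e_\varphi,\qquad Q_\varphi(M)=(M/M\mathfrak b)e_\varphi .
\]
So $N_\varphi$ is dual to the $\varphi$-eigenspace of $J(M)^{I_1}$. Let $\supp M$ be the set of $\varphi$ with $N_\varphi\neq0$. There are pro-free $\cO$-modules $\wt N_\varphi$ lifting $N_\varphi$ such that
\begin{equation}\label{decomp}
M\cong\bigoplus_{\varphi}\wt N_{\varphi}\,\widehat\otimes\,e_{\varphi}(\Lambda\rtimes H).
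\end{equation}
Fix $\varphi$ such that $\varphi\alpha^j\notin\supp M$ for $0<|j|\leq2$. Then \eqref{decomp} gives an exact sequence
\begin{equation}\label{Qseq}
0\to N_\varphi^3\to Q_\varphi\to N_\varphi\to0,\qquad(n_0,n_1,n_2)\mapsto n_0p+n_1XY+n_2YX.
\end{equation}

Let $V$ be an $I$-type or the double of one, of dimension at most $4$. We call $V$ \emph{adapted} to $\varphi$ if one monomial $\xi=x^iy^j$ has character $\varphi$ and no other monomial has its character in $\supp M$. The \emph{position} of $V$ is then
\[
(A,B)=(i(j+1),(i+1)j).
\]

\begin{lem}\label{three}
Let $V$ be adapted to $\varphi$. The map $m\mapsto m\otimes\xi$ induces an isomorphism $N_\varphi\cong M(V)/p$ and a surjection $Q_\varphi\to M(V)/p^2$. The latter takes the operators $XY$ and $YX$ to $pA$ and $pB$. If $V_0,V_1,V_2$ are adapted and their positions are affinely independent modulo $p$, then $Q_\varphi\to\bigoplus_iM(V_i)/p^2$ is injective.
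\end{lem}

\begin{proof}
By \eqref{decomp}, $M(V)=\wt N_\varphi\otimes\xi$. On $V$ we have $X=x\partial_y$ and $Y=py\partial_x$, so $XY\xi=pA\xi$ and $YX\xi=pB\xi$. The ideal $\mathfrak b$ is topologically spanned by elements $p^lw$, where $w$ is a word of length $h$ in $X,Y$ and $h+2l\geq3$. Such an element can take $\xi$ to a non-zero multiple of $\xi$ only if $w$ has $h/2$ letters $Y$, and the multiple is then divisible by $p^2$. This proves the first assertions.

An element of the kernel of the last map lies in $N_\varphi^3$. It satisfies $n_0+An_1+Bn_2=0$ at the three positions, so it is zero.
\end{proof}

For $\varphi$ in a generic orbit we shall use the regular types
\[
V_0(\varphi)=\varphi,\qquad V_1(\varphi)=W_1\otimes\varphi\ra^{-1},\qquad V_2(\varphi)=W_1\otimes\varphi\rd^{-1}.
\]
If $\supp M$ lies in the orbit, they are adapted to $\varphi$, with positions $(0,0)$, $(1,0)$, $(0,1)$.

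Now assume that $M$ is a $K$-module. For $V=W\otimes\theta$ put $V^s=W\otimes\theta^s$, and define
\[
\cS\colon\Hom_I(V,\widehat M)\to\Hom_I(V^s,\widehat M),\qquad(\cS f)(w)=\sum_\lambda n_\lambda s\,f((n_\lambda s)^{-1}w).
\]
If $\theta\neq\theta^s$, then $\cS^2=p$.

\begin{lem}\label{intertwine}
Let $\dim V=2$. Assume that $V$ is adapted to $\varphi$ with $\xi=x$, that $V^s$ is adapted to $\varphi^s$ with $\xi=y$, and that $3\leq m=m(\varphi)\leq p-2$. Under the isomorphisms of Lemma \ref{three}, the map $\cS$ from $V^s$ to $V$ reduces to $T_s$. The map $\cS$ from $V$ to $V^s$ reduces to $\frac m{m-1}T_s$.
\end{lem}

\begin{proof}
The first claim is the identity $(\cS f)(x)=T_sf(y)$. For the second, work modulo $p$. Let $f\in\Hom_I(V,J(M))$, $v=f(x)$, $w=f(y)$, and put $A_j=\sum_\lambda\lambda^jn_\lambda s$. Then
\[
(\cS f)(x)=A_0w,\qquad(\cS f)(y)=A_0v-A_1w.
\]
The first vector is $I_1$-fixed, and its character is not in $\supp M$. So $A_0w=0$. Apply $s$ to this, and use $sn_\lambda s=n_{1/\lambda}s\begin{mat}\lambda&1\\0&-1/\lambda\end{mat}$ for $\lambda\neq0$. We get
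\[
w=\pm(A_{p-m}v-A_{p+1-m}w).
\]
Now $XA_j=-jA_{j-1}$ and $X^2w=0$. Applying $X^{p-m}$ gives $A_0v=(1-m)A_1w$. Hence $(\cS f)(y)=\frac m{m-1}A_0v$.
\end{proof}

\subsection{The linear group}\label{linear}
Let $\psi\in\fo$ be small, $r=m(\psi)$ and $\chi=\psi^2\ra$. Then $m(\chi)=2r+1$ lies in $[7,p-6]$. Thus $\chi\alpha^j\notin\{\chi,\chi^s\}$ for $0<|j|\leq3$.

By \cite{Vig}, modules over the pro-$p$ Iwahori Hecke algebra of $G$ that are supported on $\{\chi,\chi^s\}$ are equivalent to modules over $k[u,u']/(uu')$. We normalize this by letting
\[
u=T_s\nu,\qquad u'=\tfrac{2r+1}{2r}\,\nu^{-1}T_s
\]
act on $\cL_\chi$. A point $(u_0,u_0')$ gives a simple module, hence an irreducible representation of $G$. There is a unique $\rhobar$ with scalar endomorphisms whose \emph{atome automorphe} $\beta$ \cite{Col} has this representation as its socle. It is of type (I) at the origin, of type (II) if $u_0\neq0$, and of type (III) if $u_0'\neq0$. All generic $\rhobar$ arise in this way.

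Fix such a $\rhobar$. Its deformation ring $R$ is a power series ring over $\cO$ in three variables, and it equals the deformation ring of the trace of $\rhobar$. Let $P$ be the projective envelope of the dual of the socle of $\beta$. We use the following facts from \cite{Pas13} and \cite[\S6]{Pas15}, together with \cite{Kis08} and \cite[\S4]{CEG16} for the last sentence.
\begin{enumerate}
\item[(P1)] $\End(P)=R$. The module $P$ is flat over $R$ and projective over $\cO\llbracket K\rrbracket$, and $P/\fm_RP=\beta^\vee$. Its fibre at $\rho$ is dual to $\Pi(\rho)$.
\item[(P2)] The ring $R(V')=R/\operatorname{Ann}P(V')$ is reduced and $\cO$-flat. It parametrizes the potentially semi-stable lifts, potentially crystalline for regular $V$, with the Hodge--Tate weights and inertial type prescribed by $V'$. For regular $V$, the ring $R(V')[1/p]$ is zero or regular of dimension one, and the Hecke operator acts on $P(V')$ by an element $a_V$ of it, the trace or an eigenvalue of Frobenius.
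\end{enumerate}
For $\varphi^2=\psi^2$, the doubles $V_i'=V_i(\varphi)'$ do not depend on $\varphi$. They are adapted to $\chi$ for $P$, with $\xi=x$, $x^3$ and $xy^2$. If $V_i(\varphi)$ has position $(A,B)$, then $V_i'$ has position
\begin{equation}\label{affine}
(A',B')=(1+2A+2B,\ 4B).
\end{equation}
Put $R_0=R(V_0')$, and let $\fI$ be the kernel of $R\to R_0/p$.

\begin{prop}\label{galois}
\begin{enumerate}
\item[(i)] $R_0$ is the completion of $\cO[\mathbf u,\mathbf u']/(\mathbf u\mathbf u'-p)$ at the point $(u_0,u_0')$ of the special fibre, and $\mathbf u=a_{V_0(\psi)}$. In particular, $R_0$ is regular.
\item[(ii)] $\fI$ is generated by a regular sequence $p,f_1,f_2$ such that, for $i=0,1,2$, we have $(f_1,f_2)\equiv p(A',B')$ modulo $p^2$ in $R(V_i')$.
\item[(iii)] $R(V')=0$ if $V$ is a character of $H$ outside $\fo$, and also if $V$ is the $K$-type lifting $\sigma(\nu\psi)$.
\end{enumerate}
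\end{prop}

\begin{proof}
(i) By Ollivier's equivalence \cite{Oll}, $J(P)^{I_1}$ is the injective hull of the simple module $\beta^{I_1}$. So $N_\chi(P)$ is the completion of $k[u,u']/(uu')$ at $(u_0,u_0')$. It is cyclic over $R$. By Lemma \ref{three}, $P(V_0')$ is free of rank one over $R_0$, and $R_0/p$ is this completion.

Write $V=V_0'$. For $f\in\Hom_I(V,\widehat P)$ define $f^s\in\Hom_I(V^s,\widehat P)$ by $f^s(w)=p\nu f(\nu^{-1}w)$. Then $f^s(y)=\nu f(x)$, and $f\mapsto f^s$ is bijective. Define $\mathbf u,\mathbf u'\in R_0$ by $\cS f^s=\mathbf uf$ and $\cS f=\mathbf u'f^s$. Evaluation at $x$ shows that $\mathbf u$ is the Hecke operator, and $\cS^2=p$ gives $\mathbf u\mathbf u'=p$. By Lemma \ref{intertwine}, $\mathbf u$ and $\mathbf u'$ reduce to $u$ and $u'$. Since $R_0$ is $\cO$-flat, (i) follows.

(ii) We claim that $\chi$ occurs only once in $\beta[\fn^3]$. If $\beta$ is supersingular, it is a quotient of four strings with socles $\chi,\chi^s$ by a diagonal copy of $\beta^{I_1}$ \cite[Theorem 6.3]{Pas10}. Otherwise, for some $\kappa\in\{\chi,\chi^s\}$, its first constituent consists of the strings $(\kappa\alpha^{-j})_{j\geq0}$ and $(\kappa^s\alpha^j)_{j\geq0}$, and its second of the strings $(\kappa^s\alpha^{-j})_{j\geq1}$ and $(\kappa\alpha^j)_{j\geq1}$. In both cases the claim follows from the bounds on $m(\chi)$.

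So $Q_\chi(P)$ is cyclic over $R$, and there are $f_1,f_2\in\fI$ that act on it as $XY$ and $YX$. Lemma \ref{three} gives the congruences. By \eqref{Qseq}, the elements $p,f_1,f_2$ are linearly independent in $\fI/\fm_R\fI$. As $R/\fI$ is a complete intersection of codimension three, they generate $\fI$.

(iii) The monomials of $\Sym^1\otimes\varphi^2$ have characters $\varphi^2\ra$ and $\varphi^2\rd$. By parity, one of these lies in $\{\chi,\chi^s\}$ only if $\varphi\in\fo$. In the second case, since $\nu\psi$ is small, $V'$ reduces to the irreducible weight $\sigma(\chi^s\alpha)$. This weight does not embed into $\beta$.
\end{proof}

\section{A global Shimura correspondence}

Let $F$ be a totally real field of even degree in which $p$ splits completely. Let $\Gamma$ be the unit group of the quaternion algebra $D$ over $F$ that is ramified exactly at the infinite places. We view $\Gamma$ inside $\bG=\GL_2(\bA_f)$. Let $\wt\bG$ be the metaplectic cover, defined at every place by the same cocycle as $\wt G$. It comes with splittings over $K_v=\GL_2(\cO_v)$ for odd $v$. For $x,y$ in a quadratic \'etale algebra $F'\subset M_2(F_v)$, the commutator of their lifts is
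\begin{equation}\label{comm}
(x,y)_{F'}\,(Nx,Ny)_{F_v}=(\bar x,y)_{F'},
\end{equation}
see \cite[\S0.1]{KP84}. The square of a lift of $\delta$ does not depend on the lift, and we write $\tilde\delta^2$ for it.

\begin{lem}
The cover $\wt\bG$ splits over $\Gamma$.
\end{lem}

\begin{proof}
The canonical extension of $\SL_1(D)$ by $\mathbf K_2$ gives a double cover of its adelic points, split over the group $\Gamma^1$ of rational points \cite[Theorem 4.7 and \S10]{BD}. This cover is metaplectic at the finite places. It splits at the real places, where the group is $\mathrm{SU}(2)$. So $\wt\bG$ splits over $\Gamma^1$. The splitting is invariant under conjugation by $\Gamma$, because the canonical extension has no non-trivial automorphisms.

Hence the preimage of $\Gamma$ is pulled back from a central extension of the group of reduced norms. That group consists of totally positive elements, so it is free abelian. It remains to show that the extension is commutative. Let $a,b$ be totally positive. Weak approximation gives a point of the rational quadric $aw^2-x^2=bz^2-y^2$ at which the common value $d$ is totally positive. Then $a$ and $b$ are norms from $F'=F(\sqrt{-d})$, which embeds into $D$. Lifts of elements of $F'^\times$ commute, by \eqref{comm} and the product formula.
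\end{proof}

Fix any splitting. It sends $\delta^2$ to $\tilde\delta^2$. Let $\zeta_F$ be a character of finite order of $(\bA_f^\times)^2$ with $\zeta_F(z^2)=\operatorname{sign}N_{F/\bQ}(z)$ for $z\in F^\times$. Let $W=\bigotimes_{v|p}W_{n_v}$ and $W'=\bigotimes_{v|p}W'_{n_v}$.

Let $\wt\cA(W)$ be the space of smooth genuine functions $f\colon\wt\bG\to W^\vee$ with $f(\gamma g)=\gamma f(g)$ for $\gamma\in\Gamma$, such that $W\otimes\wt\cA(W)$ has central character $\zeta_F$. Define $\cA(W')$ on $\bG$ in the same way, with $\zeta_F(z^2)\varepsilon(z)$ in place of $\zeta_F$. By Jacquet--Langlands, $\cA(W')$ is a multiplicity-free sum of cuspidal representations.

An irreducible genuine representation of $\wt T_v$ is determined by its central character $\kappa$ on $T_v^{\sq}$, and it has dimension $[F_v^\times:F_v^{\times2}]$. Put
\[
\kappa'(\diag(a,d))=\kappa(\diag(a^2,d^2))\,|d|.
\]

\begin{thm}\label{global}
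Let $S$ be a finite set of finite places containing those above $2$. Put $K^S=\prod_{v\notin S}K_v$, and let $\Jac_S$ be the Jacquet module at $S$. For every $\kappa=(\kappa_v)_{v\in S}$, the multiplicity of the irreducible representation with central character $\kappa$ in $\Jac_S\wt\cA(W)^{K^S}$ equals the multiplicity of $\kappa'$ in $\Jac_S\cA(W')^{K^S}$.
\end{thm}

\begin{proof}
Give volume one to $K_v$, to $T(\cO_v)$, and to the maximal compact subgroups of $Z_v$ and of $Z_v^{\sq}$. For regular $\delta\in\GL_2(F_v)$ with $\tr\delta\neq0$, put
\[
\delta^*=\tilde\delta^2\cdot(\tr\delta,-\det\delta)_v .
\]
The map $\delta\mapsto\delta^*$ commutes with conjugation, and $(z\delta)^*=z^2\delta^*$. For diagonal $\delta$ we have $\delta^*=(\delta^2,1)$, because $(a+d,-ad)=(d,a)$. Say that test functions $\tilde f$ and $f$ \emph{match} if their orbital integrals satisfy
\[
O_{\delta^*}(\tilde f)=|\det\delta/\tr\delta|_v\,O_\delta(f)\quad\text{for all such $\delta$.}
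\]

\emph{The units match at odd $v$.} Both sides vanish unless, after scaling, $\det\delta$ is a unit and $\tr\delta$ is integral. If $\tr\delta$ is a unit, then $\delta$ and $\delta^2$ generate the same order, and $\delta^*$ lies in the splitting of every conjugate of $K_v$ that contains $\delta$. So the orbital integrals are equal.

Suppose that $m=v(\tr\delta)>0$, and let $q$ be the order of the residue field. Then $\delta$ generates the maximal order of an unramified algebra, which is split if and only if $z=-\det\delta$ is a square. In the split case, $O_{\delta^*}=|a^2/d^2-1|^{-1}O_\delta=q^mO_\delta$. Otherwise $\delta$ fixes a single vertex of the tree, and $\delta^2$ fixes the ball of radius $m$ around it. Write $\delta^2=zy$, where $y$ generates a pro-$\ell$ group and $\ell$ is the residue characteristic. Conjugation by $g$ multiplies the lift of $z$ by $(z,\det g)$, while $y$ has a unique pro-$\ell$ lift. So a vertex at distance $j$ contributes the sign $(-1)^j(\tr\delta,z)=(-1)^{j+m}$, and
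\[
O_{\delta^*}/O_\delta=(-1)^m\Bigl(1+\sum_{j=1}^m(-1)^j(q+1)q^{j-1}\Bigr)=q^m .
\]

\emph{Test functions at $v\in S$.} Let $C$ be a deep principal congruence subgroup, and let $t=\diag(a,d)$ with $|a|<|d|$. The set $CtC$ consists of the $C$-conjugates of elements of $t(C\cap T_v)$. The orbital integral of $\operatorname{vol}(C)^{-1}\mathbf 1_{CtC}$ at such an element is $\operatorname{vol}(C\cap T_v)^{-1}$. By Casselman's theory of canonical liftings, its trace on an admissible $\pi$ is $|d/a|$ times the trace of $t$ on $(\Jac\pi)^{C\cap T_v}$. The same holds on the cover for $t\in T_v^{\sq}$, since such $t$ are central in $\wt T_v$.

Let $h$ be a locally constant function on $T_v$. Assume that it is invariant under the $2$-torsion of $T_v$, transforms by the inverse central character, and is compactly supported modulo $Z_v$ in the region $|a|<|d|$. Put $\tilde h(t^2)=|a|h(t)$. Linear combinations of the functions above, averaged over the centers, give matching $f$ and $\tilde f$ with orbital integrals $h$ and $\tilde h$. Put $w=[\cO_v^\times:\cO_v^{\times2}]=2/|2|_v$. Then
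\begin{align*}
\tr\pi(f)&=\int_{T_v/Z_v}h(t)\,|d/a|\,\Theta_{\Jac\pi}(t)\,dt,\\
\tr\tilde\pi(\tilde f)&=w^{-2}\int_{T_v/Z_v}h(t)\,|d/a|\,|d|\,\Theta_{\Jac\tilde\pi}(t^2)\,dt .
\end{align*}
An irreducible constituent of $\Jac\tilde\pi$ has dimension $2w$. So it contributes $2/w=|2|_v$ times the contribution of $\kappa'$. The product of these constants over $S$ is $2^{-[F:\bQ]}$.

\emph{The geometric sides.} They are sums over conjugacy classes in $\Gamma/F^{\times2}$ and in $\Gamma/F^\times$. By our choice at $S$, only non-central elements of non-zero trace contribute. The term of $\gamma$ on the cover vanishes unless its lift commutes with the finite id\`eles of $F'=F(\gamma)$. By \eqref{comm}, $\gamma$ is then a square at all finite places of $F'$, so $\gamma=\delta^2$. Thus $\delta\mapsto\delta^2$ matches the relevant classes, and the centralizer is $F'^\times$ on both sides. We compare the three factors of each term.

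By the product formula, $\tilde\delta^2=\delta^*\operatorname{sign}N_{F/\bQ}(\tr\delta)$. So the ratio of the orbital integrals is
\[
\operatorname{sign}N_{F/\bQ}(\tr\delta)\prod_{v\nmid\infty}|\det\delta/\tr\delta|_v=N_{F/\bQ}(\tr\delta^{-1}).
\]
Next, the identity $\tr\Sym^n(g^2)\tr g=\tr\Sym^{2n+1}(g)$ gives
\[
\tr W^\vee(\delta^2)\,N_{F/\bQ}(\tr\delta^{-1})=\tr W'^\vee(\delta).
\]
Finally, the ratio of the volumes is the volume of $\bA_f^\times/(\bA_f^\times)^2$ modulo the discrete group $F^\times/F^{\times2}$. This is
\[
\frac{|\mathrm{Cl}_F/2|}{|\cO_F^\times/\cO_F^{\times2}|\,|\mathrm{Cl}_F[2]|}=2^{-[F:\bQ]}.
\]
The two constants agree. The theorem follows by varying $h$, using the linear independence of characters.
\end{proof}

At an odd place $v$, Savin's isomorphism identifies the genuine Iwahori Hecke algebra with that of $\GL_2(F_v)$, see \cite{Sav} and \cite[\S6.1]{W1}. We normalize it so that $T_s\mapsto T_s$ and $U^2\mapsto q_vU$. It is then defined over $\bZ[1/q_v]$, and it matches the exponent $\kappa$ with $\kappa'$. It also identifies the spherical Hecke algebras.

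\begin{cor}\label{globalcor}
The multiplicities in Theorem \ref{global} remain equal on each generalized eigenspace of the spherical Hecke algebras outside $S$. At places above $p$ we may replace the Jacquet modules by the multiplicity spaces of a type $V$ and of its double $V'$. For regular $V$, the eigenvalues of the two Hecke operators then agree.
\end{cor}

\begin{proof}
At a fixed level only finitely many systems of eigenvalues occur, and a finite set $S_1$ of places separates them. Apply the theorem to $S\cup S_1$, with unramified exponents at $S_1$. A module of finite length over the Iwahori Hecke algebra is determined up to semi-simplification by its exponents. So both sides have the same semi-simplification at $S_1$, and we may take $K_v$-invariants. After a twist, the same argument treats $K$-types.

For $I$-types, note that in characteristic $0$ the $I_1$-invariants map isomorphically onto the $(T\cap I_1)$-invariants of the Jacquet module. Each character of $H$ that extends $\kappa|_{H^{\sq}}$ occurs once in the corresponding representation of $\wt T$. On highest weight vectors, $U^2$ acts by $p^{2n+2}\kappa(\diag(p^2,1))$, and $U$ acts by $p\cdot p^{2n+1}\kappa'(\diag(p,1))$. These numbers are equal.
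\end{proof}

\section{Patching}

Fix $\psi$, $(u_0,u_0')$, $\rhobar$ and $R$ as in Section \ref{linear}.

\begin{definition}
An \emph{arithmetic module} is a compact $\wt G$-module $M$ with a commuting action of $R$ that satisfies the following conditions.
\begin{enumerate}
\item[(A1)] $M$ is finitely generated over $R\llbracket K\rrbracket$ and projective over $\cO\llbracket K\rrbracket$.
\item[(A2)] $M(V)=0$ if $R(V')=0$. For regular $V$, the ring $R$ acts on $M(V)$ through $R(V')$, the module $M(V)[1/p]$ is locally free of rank one over $R(V')[1/p]$, and the Hecke operator acts by $a_V$.
\item[(A3)] $M(\varphi)$ is free of rank one over $R_0$ for all $\varphi\in\fo$.
\end{enumerate}
\end{definition}

\begin{thm}\label{exists}
Arithmetic modules exist.
\end{thm}

\begin{proof}
\emph{Globalization.} There are a field $F$ as above, in which $2$ also splits completely, and a totally odd automorphic representation $\bar r$ of its Galois group with the following properties. It is absolutely irreducible over $F(\zeta_p)$ and unramified outside $p$. At every $v|p$ it is an unramified twist of $\rhobar$. At every $v|2$ the ratio of its Frobenius eigenvalues is not $1$ or $2^{\pm1}$. This is the construction of \cite[Appendix A]{GK}. Its inputs \cite[Proposition 3.2]{Cal} and \cite[\S8.2]{Sno} allow us to add the places above $2$ to those with prescribed behaviour. Fix $v_0|p$. Twisting $M$ by $\eta\circ\det$ twists $\rhobar$ by $\eta^2$, so we may assume that $\bar r$ restricts to $\rhobar$ at $v_0$.

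The Teichm\"uller lift of $\omega^{-2}\det\bar r$ is even at every finite place and odd at every real place. So it has the form $\zeta_F(z^2)$ on finite id\`eles, with $\zeta_F$ as in the previous section. We fix the determinant of global deformations to be $\varepsilon^2$ times this lift. Galois representations of automorphic forms are normalized to be compatible with $\Pi(-)$ at the places above $p$.

We need the following consequence of the Breuil--M\'ezard conjecture and of Kisin's proof of the Fontaine--Mazur conjecture, see \cite[\S2.2]{Kis09} and \cite{Pas15}.
\begin{enumerate}
\item[($*$)] Choose for each $v|p$ a regular type $V_v$ and an irreducible component of its deformation ring. Then $\bar r$ has an automorphic lift with the fixed determinant that is unramified outside $p$ and lies on these components.
\end{enumerate}

\emph{Spaces of forms.} At each $v|p$ other than $v_0$, fix a type whose deformation ring is formally smooth. If $\rhobar$ is reducible take $V_0(\psi)$, by Proposition \ref{galois}. Otherwise take the $K$-type lifting $\sigma(\psi)$, whose double is in the Fontaine--Laffaille range.

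At $v|2$ all lifts of $\bar r$ are unramified, and the lifting ring is formally smooth. A choice of Frobenius eigenvalue determines a mod-$p$ exponent $\bar\kappa_v$. The matrices $\diag(a,d)$ with $d$ a square form a subgroup over which the cover splits, and its preimage is maximal abelian in $\wt T_v$. Extend $\bar\kappa_v$ to this subgroup. Take a deep congruence level $C$ at $v$, and localize at the corresponding maximal ideal of the algebra generated by the operators $[CtC]$, for contracting $t$ in the subgroup. After inverting $p$, this selects one line in each constituent of the Jacquet module that lifts $\bar\kappa_v$.

At the places of a Taylor--Wiles set $Q$, take the usual level with diamond group $\Delta_Q$, and localize at an eigenvalue of $U^2$. At all other places except $v_0$, take the level $K_v$. Let $\wt S_Q$ be the space of $p$-adically continuous genuine forms on $\Gamma\backslash\wt\bG$ with these conditions, infinite level at $v_0$ and central character $\zeta_F$, localized at $\bar r$. It has the three properties on which patching rests.
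\begin{enumerate}
\item[(a)] The stabilizers in $\Gamma/F^{\times2}$ have order prime to $p$, since $[F(\zeta_p):F]>2$. So the dual of $\wt S_Q$ is finitely generated and projective over $\cO[\Delta_Q]\llbracket K\rrbracket$.
\item[(b)] By Corollary \ref{globalcor} and multiplicity one, for regular $V$ the space $\Hom(V,\wt S_Q)[1/p]$ is a sum of lines. They are indexed by the linear automorphic forms of type $V'$ that satisfy the same conditions, and they have the same eigenvalues. For any $V$ the space vanishes if there are no such forms. By \eqref{capture}, the global deformation ring therefore acts on $\wt S_Q$, with the usual compatibilities at $p$ and at $Q$. The characters of the $p$-group $\Delta_Q$ get squared, which is an automorphism.
\item[(c)] The $\Delta_Q$-invariants of $\wt S_Q$ are isomorphic to $\wt S_\emptyset$. The standard proof only uses the integral Iwahori Hecke algebras at $Q$, and these are the same as for $\GL_2$.
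\end{enumerate}

\emph{The patched module.} The construction of \cite[\S2]{CEG16} now applies. It gives a $\wt G$-module $M_\infty$ over $R_\infty=R\llbracket z_1,\dots,z_h\rrbracket$, which is finitely generated over $R_\infty\llbracket K\rrbracket$ and projective over $\cO\llbracket K\rrbracket$. By (b), $M_\infty(V)=0$ if $R(V')=0$. For regular $V$, the module $M_\infty(V)$ is maximal Cohen--Macaulay over $R(V')\llbracket z_1,\dots,z_h\rrbracket$, and the Hecke operator acts on it by $a_V$. So it is locally free after inverting $p$. By ($*$) every component contains an automorphic point, and by (b) the fibre there is a line. So the rank is one.

For $\varphi\in\fo$ the ring $R(\varphi')=R_0$ is regular, so $M_\infty(\varphi)$ is free of rank one. For $\varphi\notin\fo$ it vanishes, by Proposition \ref{galois} (iii). Hence $z_1,\dots,z_h$ is a regular sequence on $M_\infty/M_\infty\fm_\Lambda$. Therefore $M=M_\infty/(z_1,\dots,z_h)$ is projective over $\Lambda$, and so over $\cO\llbracket K\rrbracket$. It is arithmetic.
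\end{proof}

\section{Deformations of genuine representations}

Let $M$ be an arithmetic module. Put $J=J(M)$ and $\tau=J[\fm_R]$. By Proposition \ref{galois} (iii) and (A3), $\supp M=\fo$.

\begin{lem}\label{hull}
The $\cH$-module $J^{I_1}$ lies in the chart of $\psi$, and it is the injective hull of $\sm(u_0,u_0')$ in that chart. Moreover, $\tau^{I_1}=\sm(u_0,u_0')$.
\end{lem}

\begin{proof}
By Proposition \ref{galois} (iii) and (A2), the weight $\sigma(\nu\psi)$ does not embed into $J$. So $T_s$ is injective on $\cL_{\nu\psi}$. Since $J$ is injective over $K$, the complex formed by the maps $T_s$ between $\cL_{\nu\psi}$ and $\cL_{(\nu\psi)^s}$ is exact. So $T_s$ is bijective on $\cL_{\nu\psi}$, and $S_1$ is bijective on $\cL_\psi$.

On $M(\psi)\cong R_0$ the operator $S_0S_1$ acts by $\mathbf u$. As $S_0^2=p$, the operator $S_1^{-1}S_0$ acts by $p/\mathbf u=\mathbf u'$. Now apply Proposition \ref{galois} (i).
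\end{proof}

\begin{prop}\label{flat}
$M$ is flat over $R$, and $\gr\tau^\vee\cong(\tau^{I_1})^\vee\otimes k[X,Y]/(XY)$.
\end{prop}

\begin{proof}
Let $\varphi^2=\psi^2$, and let $f_1,f_2$ be as in Proposition \ref{galois}. By (A2) they act on $M(V_i(\varphi))/p^2$ as $pA'$ and $pB'$. Together with \eqref{affine} and the injectivity in Lemma \ref{three}, this gives
\[
f_1=p+2XY+2YX,\qquad f_2=4YX\qquad\text{on }Q_\varphi(M).
\]
Conjugation by $\nu$ gives the same formulas for the other four $\varphi\in\fo$, with $X$ and $Y$ interchanged.

Hence $f_1$ and $f_2$ raise the $\fn$-adic filtration on $M/p$ by two. On each summand of
\[
\gr(M/p)=\bigoplus_{\varphi\in\fo}N_\varphi\otimes\gr(\Lambda/p)
\]
they induce multiplication by two independent linear forms in $XY$ and $YX$. So $p,f_1,f_2$ is a regular sequence on $M$, and
\[
\gr(M/\fI M)=\bigoplus_{\varphi\in\fo}N_\varphi\otimes k[X,Y]/(XY).
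\]
Each $N_\varphi$ is free of rank one over $R/\fI$. Thus $M/\fI M$ is flat over $R/\fI$, and $\operatorname{Tor}_1^R(R/\fI,M)=0$. The local criterion gives flatness. The formula for $\gr\tau^\vee$ follows on reducing modulo $\fm_R$.
\end{proof}

\begin{thm}\label{universal}
\begin{enumerate}
\item[(i)] If $\rhobar$ is of type {\rm(I)} or {\rm(III)}, then $\tau=\cT(\sm(0,u_0'))$. It is a non-split extension of $\pi_s$ by $\pi_l$.
\item[(ii)] If $\rhobar$ is of type {\rm(II)}, then $\tau$ is the non-split extension of another principal series by $\pi=\cT(\sm(u_0,0))$. Moreover, $M$ is the projective envelope of $\pi^\vee$, and $\End(M)=R$.
\item[(iii)] In all cases $M$ is the universal deformation of $\tau^\vee$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\sm=\tau^{I_1}$, which has dimension $8$. By Proposition \ref{flat}, $e(\tau)=16$. By Lemma \ref{mult} and (W1), $\tau$ has length at most two. Since $J$ is injective over $\Lambda/p$, taking $I_1$-invariants gives an injection
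\begin{equation}\label{extinj}
\Ext^1_{\wt G}(\cT(\sm'),J)\hookrightarrow\Ext^1_{\cH}(\sm',J^{I_1})
\end{equation}
for every $\cH$-module $\sm'$.

(i) The representation $\cT(\sm)$ has length at most two. Its image in $\tau$ contains $\sm$, so both $\pi_s$ and $\pi_l$ occur in the image. Thus $\cT(\sm)=\tau$. It is non-split because $\sm$ is. By Lemma \ref{hull} and \eqref{extinj},
\begin{equation}\label{relinj}
\Hom(\tau,J)=k,\qquad\Ext^1(\tau,J)=0.
\end{equation}

(ii) The socle of $\tau$ is $\pi$, and $\tau/\pi$ is irreducible. The space $\tau[\fn^2]/\sm$ has dimension $16$, while $\pi[\fn^2]/\sm$ has dimension $8$. So $(\tau/\pi)^{I_1}$ contains an $8$-dimensional space with characters outside $\fo$. Hence $\tau/\pi$ is a principal series different from $\pi$, and (W3) determines $\tau$.

The target of \eqref{extinj} vanishes for every simple $\sm'$. For $\sm'=\sm$ this is Lemma \ref{hull}. Any other simple module has a different orbit or a different central character \cite[\S3.3]{W1}. By (W1), the $p$-divisible module $M^\vee$ is therefore injective, with socle $\pi$. This gives \eqref{relinj} again. As $M$ is flat and $\pi$ occurs once in $\tau$, the $R$-module $\Hom(M,M)$ is free of rank one.

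(iii) By flatness, $M$ is a deformation of $\tau^\vee$. By \eqref{relinj}, $\Ext^1(\tau,\tau)=\Hom(\tau,J/\tau)$. Three generators of $\fm_R/p$ embed $J/\tau$ into $J^3$, so this space has dimension at most three. It contains the three-dimensional space
\[
\Hom(\tau,J[\fm_R^2]/\tau)=(\fm_R/(p,\fm_R^2))^\vee .
\]
So the classifying map from the universal deformation ring to $R$ is an isomorphism on tangent spaces. As $R$ is formally smooth, the map is an isomorphism.
\end{proof}

We put $\tau(\rhobar)=\tau$. It does not depend on $M$. For a point $\rho\colon R\to\cO_L$, with $L/\cO[1/p]$ finite, put
\[
\wt\Pi(\rho)=\Hom^{\mathrm{cts}}_{\cO_L}(M\otimes_R\cO_L,L).
\]
This is an admissible unitary Banach space representation with reduction $\tau$.

\begin{lem}\label{natural}
Let $M_1,M_2$ be arithmetic modules for generic $\rhobar_1,\rhobar_2$ with the same semi-simplification, so that both are modules over the same ring $R$. Then every continuous $\wt G$-equivariant map $g\colon M_1\to M_2$ is $R$-linear.
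\end{lem}

\begin{proof}
By \eqref{capture}, it is enough to show this on $M_1(V)\to M_2(V)$ for $K$-types $V$. This map commutes with $a_V$. A crystalline representation with given weights and determinant is determined, up to semi-simplification, by the trace of Frobenius. So $a_V$ separates the geometric points of the two curves $\operatorname{Spec}R(V')[1/p]$, and it is unramified outside finitely many points.

Let $y$ be a point of the second curve, and let $h$ be the minimal polynomial of $a_V(y)$. Then $h(a_V)$ generates the maximal ideal of $y$ on the second curve, and that ideal or the unit ideal on the first, with finitely many exceptions $y$. The residue field at $y$ is generated by $a_V(y)$. So $g$ is $R$-linear modulo almost all $y$, and hence $R$-linear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Theorems \ref{exists} and \ref{universal} give the isomorphism. The space $\Hom_K(V,\wt\Pi(\rho))$ is dual to the fibre of $M(V)$ at $\rho$, and $\Hom_K(V',\Pi(\rho))$ is dual to the fibre of $P(V')$. So the compatibility follows from (A2) and (P2).

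Two isomorphisms with this property differ by an automorphism of $R$ that preserves $\operatorname{Spec}R(V')[1/p]$ and $a_V$ for every $K$-type $V$. It fixes all points of these curves. They are Zariski dense, by \eqref{capture} and because $R$ acts faithfully on $M$. So the automorphism is the identity.
\end{proof}

\section{Banach space representations}

We use the formalism of \cite[\S4]{Pas13}, which is valid for any $p$-adic analytic group. Let $P$ be a finite sum of projective envelopes of duals of irreducible representations. Let $\Theta$ be a lattice in an absolutely irreducible admissible unitary $\wt\Pi$, and let $\Theta^d$ be its compact dual. Suppose that one of the irreducible representations occurs in the reduction of $\Theta$. Then $\Hom(P,\Theta^d)$ is finitely generated over $\End(P)$, and it becomes simple after inverting $p$. The image of the evaluation map is commensurable with $\Theta^d$.

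\subsection{Principal series blocks}

\begin{prop}\label{psblock}
Let $\rhobar$ be of type {\rm(II)}, and let $\pi$ be the socle of $\tau(\rhobar)$. The absolutely irreducible representations whose reduction contains $\pi$ are the continuous principal series lifting $\pi$, and the $\wt\Pi(\rho)$ with $\rho$ irreducible. The latter are pairwise distinct. The principal series $\Ind(\kappa_1\otimes\kappa_2)$ embeds into $\wt\Pi(\rho)$ if and only if
\[
\rho^{\mathrm{ss}}=\kappa_1(z^2)\oplus\kappa_2(z^2)\varepsilon^2 .
\]
\end{prop}

\begin{proof}
By Theorem \ref{universal} (ii), each such $\wt\Pi$ embeds into $\wt\Pi(\rho)$ for a unique point $\rho$ of $R$. A proper non-zero closed subrepresentation of $\wt\Pi(\rho)$ lifts $\pi$. By (W3), the universal deformation of $\pi$ is induced from the universal deformation $\kappa$ of the inducing character. So such a subrepresentation is a continuous principal series.

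Applying $\Hom(M,-)$ to the dual of this family gives a homomorphism from $R$ to the deformation ring of the character. It sends $\kappa$ to the point $\rho$ with $\Ind\kappa\subset\wt\Pi(\rho)$. For a Zariski dense set of $\kappa$, the representation $\Ind\kappa$ contains a $K$-type on which the Hecke eigenvalue is a unit. By (A2), $\rho$ is then crystalline and ordinary, and its Frobenius eigenvalues give the displayed formula. So the formula holds for all $\kappa$. Every reducible point of $R$ is of this form.
\end{proof}

Accordingly we put $\Sh(\Ind(\kappa_1\otimes\kappa_2))=\Ind_B^G(\kappa_1(z^2)\otimes\kappa_2(z^2)\varepsilon)$.

\subsection{Supersingular blocks}
Fix a generic orbit $\fo$. Let $P_s,P_l$ be the projective envelopes of $\pi_s^\vee,\pi_l^\vee$, and put $E=\End(P_s\oplus P_l)$. Let $M^0$ and $M^\infty$ be arithmetic modules for the origins of the charts of $\psi$ and of $\nu\psi$, over rings $R^0$ and $R^\infty$.

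\begin{lem}\label{embed}
The modules $P_s$ and $P_l$ are projective over $\cO\llbracket K\rrbracket$, and they embed into products of copies of $M^0$ and $M^\infty$. In particular, their only constituents are $\pi_s^\vee$ and $\pi_l^\vee$.
\end{lem}

\begin{proof}
Let $\pi\in\{\pi_s,\pi_l\}$, and let $J_\pi$ be its injective envelope. Let $J'\to J_\pi$ be the sum of all maps from $(M^0)^\vee$ and $(M^\infty)^\vee$. The source is injective over $K$. Suppose that the map is surjective on $\Hom_K(\sigma,-)$ for every weight $\sigma$. Choose a $K$-summand of $J'$ whose socle maps isomorphically onto the $K$-socle of $J_\pi$. This summand maps isomorphically onto $J_\pi$, which proves the lemma.

By (W2), $\Hom_K(\sigma,J_\pi)$ vanishes unless $\sigma=\sigma(\varphi)$ with $\varphi\in\fo$. In that case it embeds into $k[\wt T^{\pm1}]/k[\wt T]$. So it is enough to show that no power of $\wt T$ kills the image.

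We claim that $\wt T=U^2$ is not nilpotent on $\Hom_K(\sigma(\varphi),J(M))$ for one $M\in\{M^0,M^\infty\}$. For $M^0$ use Lemma \ref{hull}. If $\varphi=\psi$ or $\nu^2\psi$, the space is the kernel of $u'$ in the injective hull. If $\varphi=\nu^{\pm1}(\psi^s)$, it is the whole injective hull. In both cases $U^2$ acts as a unit times $u$. The module $M^\infty$ covers the other four characters.

Given $n$, choose $f\colon\cInd\sigma\to J(M)$ with $\wt T^{n+1}f\neq0$. The image of $\wt T^nf$ contains $I_1$-fixed vectors $v$ and $Uv\neq0$. One of them has a small character and the other a large one. So both $\pi_s$ and $\pi_l$ occur in this image. Since $J_\pi$ is injective, some map $M^\vee\to J_\pi$ does not kill $\wt T^nf$.
\end{proof}

\begin{lem}\label{rigid}
$\Ext^1(\pi,\pi)=0$ for $\pi\in\{\pi_s,\pi_l\}$.
\end{lem}

\begin{proof}
Let $\pi'$ be the other member of the pair, and write $P_\pi,P_{\pi'}$ for the two envelopes. Let $\varphi$ be a character of $\pi^{I_1}$, and put $m=m(\varphi)$. Choose $e\in P_\pi e_\varphi$ and $e'\in P_{\pi'}e_{\varphi^s}$ that map to bases of $N_\varphi(\pi^\vee)$ and $N_{\varphi^s}(\pi'^\vee)$.

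Evaluation at $e'$ is a transformation from the exact functor $\Hom(P_{\pi'},-)$ to the right exact functor $N_{\varphi^s}$. It is surjective on $\pi^\vee$ and $\pi'^\vee$, hence on $P_\pi$. The same holds for $e$. So there are maps $g\colon P_{\pi'}\to P_\pi$ and $g'\colon P_\pi\to P_{\pi'}$ with $g(e')\equiv eT_s$ and $g'(e)\equiv e'T_s$ in $N_{\varphi^s}$ and $N_\varphi$. Since $T_s^2=0$ modulo $p$, \eqref{Qseq} gives
\[
gg'(e)=n_0p+n_1XY+n_2YX\quad\text{in }Q_\varphi(P_\pi).
\]
Let $\bar n_i\in N_\varphi(\pi^\vee)=k$ be the images of the $n_i$. We compute them on the types $V=V_i(\varphi)$.

The transposes of $\cS$ reduce to $c_1T_s$ and $c_2T_s$ for constants $c_1,c_2$. We have
\[
g'(e)=c_2^{-1}e'\cS+pz\ \text{ in }P_{\pi'}(V),\qquad g(e')=c_1^{-1}e\cS+pz'\ \text{ in }P_\pi(V^s)
\]
for some $z,z'$, where the constants are lifted to $\cO$. Hence
\[
gg'(e)=p\bigl((c_1c_2)^{-1}e+c_2^{-1}z'\cS+g(z)\bigr).
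\]
The last two terms in the bracket vanish in $N_\varphi(\pi^\vee)$, because $N_{\varphi^s}(\pi^\vee)=0$ and $\Hom(P_{\pi'},\pi^\vee)=0$. By Lemma \ref{three},
\[
\bar n_0+A\bar n_1+B\bar n_2=(c_1c_2)^{-1}.
\]
For $V_0$ we have $c_1c_2=1$. Lemma \ref{intertwine} gives $c_1c_2=\frac m{m-1}$ for $V_1$. Applied to $\varphi^s$, it gives $c_1c_2=\frac{m+1}{m+2}$ for $V_2$. So $\bar n_1=-\frac1m$ and $\bar n_2=\frac1{m+1}$.

Suppose that $\mathcal E$ is a non-split self-extension of $\pi$. Then $\mathcal E^\vee$ is a quotient of $P_\pi$. Also $\mathcal E^{I_1}=\pi^{I_1}$, since $\pi^{I_1}$ has no self-extensions. The map $gg'$ becomes zero in $\mathcal E^\vee$, as it factors through $P_{\pi'}$. Therefore
\[
(m+1)\,eXY=m\,eYX\quad\text{in }\mathcal E^\vee/\mathcal E^\vee\fn^3.
\]
Take the same relation for $\nu\varphi$ and conjugate it by $\nu$. This gives $(m'+1)\,eYX=m'\,eXY$ with $m'=m(\nu\varphi)$. The determinant of these two equations is $m+m'+1$. It is non-zero in $k$, because $m+m'\in\{\frac{p-1}2,\frac{3(p-1)}2\}$. So $XY$ and $YX$ kill the four generators of $\gr\mathcal E^\vee$. This gives $e(\mathcal E)\leq8$, whereas $e(\mathcal E)=16$.
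\end{proof}

The completed \emph{conifold algebra} $\mathcal C$ is the completed path algebra over $\cO$ of the quiver with two vertices, two arrows $a_1,a_2$ in one direction and two arrows $b_1,b_2$ in the other, modulo the relations
\[
a_1b_ja_2=a_2b_ja_1,\qquad b_1a_ib_2=b_2a_ib_1 .
\]
It is the algebra attached to the small resolution of the three-dimensional quadric cone, cf.\ \cite{VdB}. It is finite over the noetherian central subring topologically generated by the elements $a_ib_j+b_ja_i$. Its corner rings at the two vertices are commutative.

\begin{proof}[Proof of Theorem \ref{thmC}]
By Lemma \ref{embed}, the objects with constituents $\pi_s^\vee,\pi_l^\vee$ are equivalent to compact $E$-modules. By Lemmas \ref{mult} and \ref{rigid}, $E$ is a quotient of the completed path algebra. We name the arrows so that the $b_j$ kill the extensions of $\pi_s$ by $\pi_l$.

For $M=M^0$ or $M^\infty$, the modules $\Hom(P_s,M)$ and $\Hom(P_l,M)$ are free of rank one, by flatness. By Lemma \ref{embed}, the resulting map $E\to M_2(R^0)\times M_2(R^\infty)$ is injective. The arrows go to multiples of the off-diagonal matrix units, so they satisfy the conifold relations. Thus $E$ is a quotient of $\mathcal C$.

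Consider the $\mathcal C$-module of any $\tau(\rhobar)$ in this block. After a change of basis of the arrows, it has $a_1=1$ and $a_2=b_1=b_2=0$. Its deformation ring is $\cO\llbracket a_2,b_1,b_2\rrbracket$. By Theorem \ref{universal}, the corresponding ring for $E$ is $R$, which has the same dimension. So the two rings are equal, and the universal $\mathcal C$-module is an $E$-module. It is faithful over $\mathcal C$, since distinct classes of paths with the same endpoints act by distinct monomials. Hence $E=\mathcal C$, which is (i).

By Theorem \ref{universal} (i) and Lemma \ref{mult}, the $\tau(\rhobar)$ attached to the points with $u_0=0$ in the two charts exhaust $\mathbf P\Ext^1(\pi_s,\pi_l)$. Within one chart, $u_0'$ and $\rhobar^{\,\mathrm{ss}}$ determine each other. The points with $u_0'\neq0$ in the two charts give the two non-split extensions with the same semi-simplification. We check that they give the same $\tau$. Choose an irreducible lift $\rho$ of type $V_0'$. It is a point of both deformation rings. By (A2), for both arithmetic modules the operator $S_1^{-1}S_0$ acts on $\cL_\psi$ in $\wt\Pi(\rho)$ by the unit $p/\mathbf u(\rho)$. The reduction of this unit is the class of $\tau$. This proves (ii).

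The module of $\wt\Pi(\rho)$ is reducible exactly where $b_1=b_2=0$. This is a smooth curve. Along it, the module is an extension between the two one-dimensional modules on which all arrows act by zero. These are the unique lifts of $\pi_s$ and $\pi_l$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\wt\Pi$ be generic and absolutely irreducible. If its reduction contains a generic principal series, then Proposition \ref{psblock} applies.

Otherwise $\wt\Pi$ corresponds to a finitely generated simple module over $\mathcal C[1/p]$. Such a module is finite dimensional, and its dimension at each vertex is at most one. In total dimension one, $\wt\Pi$ is the unique lift of $\pi_s$ or of $\pi_l$. In total dimension two, the module has a lattice, unique up to scaling, in which $(a_1,a_2)$ is a primitive vector. The $b_j$ then reduce to zero. So this lattice is a deformation of a unique point of $\mathbf P\Ext^1(\pi_s,\pi_l)$. By Theorems \ref{universal} and \ref{thmC}, $\wt\Pi\cong\wt\Pi(\rho)$ for a unique semi-simple $\rho$, and $\rho$ is not exceptional. Conversely, all these $\wt\Pi(\rho)$ are absolutely irreducible.

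Among the generic semi-simple $\rho$, the sums of two even characters are exactly the reducible lifts of residual representations of type (II). So we obtain the stated bijection, once we know that it does not depend on the choice of $\rhobar$ with given semi-simplification. For type (III), the two choices have the same $\tau$. Their arithmetic modules are then isomorphic, and the isomorphism is $R$-linear by Lemma \ref{natural}. For type (II), let $M_1,M_2$ belong to the two choices, if both are generic. Since $M_1$ is projective, a non-zero map from $M_1$ to a fibre of $M_2$ lifts to $M_2$. The lift is $R$-linear by Lemma \ref{natural}. So the two irreducible fibres at $\rho$ agree.

Property (i) holds by definition for residually trivial $\eta$. For $\eta$ with Teichm\"uller values it follows from the uniqueness in Theorem \ref{thmB}. Property (ii) follows from Theorem \ref{thmB} and (P2), and property (iii) from Theorem \ref{universal}.
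\end{proof}

\begin{remark}
We expect that the exceptional representations are, up to twist, the potentially Barsotti--Tate lifts with a tame cuspidal type. The contracted projective line would then be the space of their Hodge filtrations. We have not proved this, and it is not used above.
\end{remark}

\end{document}
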